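\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\C{\mathbb C}
\def\cA{\mathcal A}\def\cH{\mathcal H}\def\fM{\mathfrak M}\def\fs{\mathfrak s}
\def\om{\omega}\def\ga{\gamma}\def\de{\delta}\def\ep{\epsilon}\def\io{\iota}
\def\La{\Lambda}\def\Ga{\Gamma}\def\Om{\Omega}\def\vph{\varphi}
\def\lra{\longrightarrow}\def\ov{\overline}\def\wt{\widetilde}
\def\GW{\textnormal{GW}}\def\Gr{\textnormal{Gr}}\def\SW{\textnormal{SW}}
\def\IP{\textnormal{IP}}\def\Aut{\textnormal{Aut}}
\def\Fix{\textnormal{Fix}}\def\ind{\textnormal{ind}}

\begin{document}

\title{On the Non-Abelian Refinement of\\
Gromov-Witten Invariants in Dimension Four}
\author{Claude}
\date{Autonomous unpublished manuscript}
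\maketitle

\begin{abstract}
\noindent
We sort the pseudo-holomorphic curves in a symplectic four-manifold by the subgroups
of the fundamental group that they carry.
We show that the resulting counts, taken up to conjugacy in finite quotients,
are determined by the smooth structure and the canonical $\textnormal{Spin}^c$ structure.
As a consequence, every tame almost complex structure for every symplectic form on $S^1\times M$,
with $M$ hyperbolic, has an embedded torus for each closed orbit of a pseudo-Anosov flow.
Using rim tori and infinite covers, we also prove a Lefschetz theorem for symplectic tori.
It implies that a symplectic Calabi-Yau surface with $b^+=1$, $b_1=0$,
and hyperbolic or torsion fundamental group is homeomorphic to the Enriques surface.
\end{abstract}

\tableofcontents

\section{Introduction}

\noindent
A Gromov-Witten invariant adds up all curves of a given genus in a given homology class,
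and curves that can never be deformed into each other may cancel in this sum.
For curves relative to a divisor $V\subset X$, Ionel and Parker~\cite{IPrel} proposed
to recover some of the lost information from the rim tori in $X-V$.
Tehrani and Zinger~\cite{TZ} constructed this refinement by means of abelian covers
and used it to prove vanishing results,
but found the refined counts themselves hard to compute.
This paper concerns dimension four and allows arbitrary covers.
The finite covers identify the refined counts with smooth invariants,
which makes them computable for symplectic forms about which nothing else is known.
The infinite covers, together with the vanishing mechanism of~\cite{TZ},
restrict the fundamental group in ways that its finite quotients do not.

\subsection{Refined GW-invariants}

\noindent
Let $(X,\om)$ be a closed connected symplectic four-manifold
with canonical class~$K$ and canonical $\textnormal{Spin}^c$ structure~$\fs_\om$.
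{\it Throughout the paper, $(X,\om)$ is minimal and is neither rational nor ruled.}
For $A\in H_2(X;\Z)$, let
$$d(A)=\tfrac12\big(A^2-K\!\cdot\!A\big),\qquad
\cA_\om=\big\{A\in H_2(X;\Z)-\{0\}:\ d(A)=0,\ A^2\ge0\big\}.$$
For $A\in\cA_\om$ and an $\om$-tame almost complex structure~$J$,
we denote by $\ov\fM(A;J)$ the space of connected stable $J$-holomorphic maps
of degree~$A$ and genus $A^2+1$.
If $J$ is \textsf{admissible}, a generic condition recalled in Section~\ref{adm_subs},
this space consists of finitely many regular maps~$u$, each with a sign~$\ep(u)$.
The GW-invariant of \cite{LT,FO} is then
$$\GW_\om(A)=\sum_{u\in\ov\fM(A;J)}\frac{\ep(u)}{|\Aut(u)|}\,.$$

\noindent
The image of the fundamental group of the domain of~$u$ is a subgroup $\pi(u)\subset\pi_1(X)$,
defined up to conjugacy.
We call two subgroups of a group \textsf{profinitely conjugate}
if their images in every finite quotient are conjugate.
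For a profinite conjugacy class~$\cH$ of subgroups of~$\pi_1(X)$, define
\begin{equation}\label{refGW_e}
\GW_\om(A,\cH)=\sum_{u\in\ov\fM(A;J),~\pi(u)\in\cH}\frac{\ep(u)}{|\Aut(u)|}\,.
\end{equation}

\begin{thm}\label{main_thm}
The numbers~\eqref{refGW_e} do not depend on the admissible~$J$.
Suppose $\om_0$ and~$\om_1$ are symplectic forms on~$X$ as above
that induce the same orientation and satisfy $\fs_{\om_0}\cong\fs_{\om_1}$.
If $b^+(X)=1$, suppose also that $[\om_0]\!\cdot\![\om_1]>0$.
Then,
$$\GW_{\om_0}(A,\cH)=\GW_{\om_1}(A,\cH)\qquad\forall~A,\cH.$$
The assumptions hold in particular if $\om_0$ and $\om_1$ are cohomologous.
\end{thm}

\noindent
The two forms need not be deformation equivalent.
Summing over~$\cH$ gives back the smooth invariance of GW-invariants due to Taubes~\cite{T2}.
Cohomologous forms on a closed four-manifold need not be isotopic, even on the four-torus~\cite{LZ}.
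In higher dimensions, GW-classes valued in mapping spaces
do distinguish cohomologous forms~\cite{SmW}.\\

\noindent
The rim tori refinement has the same property for curves that miss the divisor.
For the empty contact vector, the cover of~\cite{TZ} is a discrete set.
The IP-counts are then indexed by the lifts of the degree to $H_2(X-V;\Z)$.
If the image of $A\in H_2(X-V;\Z)$ lies in~$\cA_\om$,
we denote the corresponding count of genus $A^2+1$ maps by $\IP_\om(A)$.

\begin{thm}\label{IP_thm}
Suppose $b^+(X)>1$ and $V\subset X$ is a connected surface of genus at least~2 with $V^2=0$.
If $\om_0$ and $\om_1$ are cohomologous symplectic forms on~$X$ as above
and $V$ is symplectic for both, then $\IP_{\om_0}(A)=\IP_{\om_1}(A)$ for all such~$A$.
\end{thm}

\subsection{Qualitative applications}

\noindent
Let $M$ be a closed oriented hyperbolic three-manifold.
A symplectic form~$\om$ on $S^1\times M$ determines a class
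$$\xi\in H^1(M;\R),\qquad \xi(c)=\om\big([S^1]\times c\big).$$
By~\cite{FV1}, $\xi$ lies in the open cone over a fibered face of the Thurston norm ball.
By Fried's theorem \cite[Expos\'e~14]{FLP}, all fibrations in this cone
are cross-sections of a single pseudo-Anosov flow~$\Phi$.
Each simple closed orbit~$\ga$ of~$\Phi$ has a nonzero fixed point index $\ind(\ga)$.
It equals $1-p$ if the return map fixes each of the $p$ stable prongs at~$\ga$ and $1$ otherwise.

\begin{thm}\label{orbit_thm}
Let $M$ be a closed oriented hyperbolic three-manifold,
$\om$ be any symplectic form on $S^1\times M$,
and $J$ be any $\om$-tame almost complex structure.
\begin{enumerate}
\item For every simple closed orbit~$\ga$ of~$\Phi$, there is an embedded $J$-holomorphic torus
homotopic to $S^1\times\ga$. The tori of distinct orbits are disjoint.
\item Suppose $J$ is admissible, $\ga\in\pi_1(M)$ is not a proper power, and $\xi(\ga)>0$.
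The signed number of $J$-holomorphic tori homotopic to $S^1\times\ga$ is $\ind(\ga)$
if $\ga$ is freely homotopic to an orbit of~$\Phi$ and is zero otherwise.
\end{enumerate}
\end{thm}

\noindent
The torus of~$\ga$ has area~$\xi(\ga)$.
Thus, the number of embedded $J$-holomorphic tori grows at least exponentially with the area.
If $\xi$ is a primitive integral class, the rate is at least the logarithm of its dilatation.
For the $S^1$-invariant forms built from a fibration,
the relation between tori and orbits goes back to~\cite{IPmaps}.
It is not known whether every symplectic form on $S^1\times M$ is equivalent to one of these.\\

\noindent
The next result does not come from finite covers.
Suppose $b^+(X)=1$ and $T\subset X$ is a symplectic torus with $T^2=0$
whose class is primitive modulo torsion.
Since $K\!\cdot\!T=0$, $K^2\ge0$, and $K\!\cdot\![\om]\ge0$ (see~\cite{MS}),
$K$ is Poincar\'e dual to $k[T]$ modulo torsion for some $k\in\Z^{\ge0}$.

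\begin{thm}\label{Lef_thm}
Suppose $b^+(X)=1$, $b_1(X)=0$, and $T$ and~$k$ are as above.
There is a connected symplectic surface $C\subset X$ of genus $k+1$,
meeting $T$ transversally in a single point, with the following property.
For every finite-index subgroup $\La\subset\pi_1(T)$,
the images of $\La$ and~$\pi_1(C)$ generate a finite-index subgroup of~$\pi_1(X)$.
\end{thm}

\noindent
A symplectic four-manifold with torsion canonical class, $b^+=1$, and $b_1=0$
is conjectured to be the Enriques surface.
By \cite{Li,Bau}, its connected finite covers have degree at most~2.
This determines its homeomorphism type if its fundamental group is residually finite~\cite{FV2}.
Theorem~\ref{Lef_thm} applies without any such assumption.

\begin{crl}\label{Enr_crl}
Suppose $K$ is torsion, $b^+(X)=1$, and $b_1(X)=0$.
Then $X$ contains two symplectic tori, meeting in a single point,
whose fundamental groups generate a subgroup of index at most~2 in~$\pi_1(X)$.
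If $\pi_1(X)$ is word-hyperbolic or is a torsion group,
then $X$ is homeomorphic to the Enriques surface.
\end{crl}

\subsection{Outline of the paper}

\noindent
Section~\ref{top_sec} collects the topological input.
Section~\ref{curve_sec} recalls Taubes's invariant and recovers the connected counts from it;
the formula used there is due to Ionel and Parker~\cite{IPRT}.
Theorems~\ref{main_thm}--\ref{orbit_thm} are proved in Section~\ref{fin_sec}.
The use of the Seiberg-Witten invariants of all finite covers follows Friedl and Vidussi~\cite{FV1}.
The detection of individual periodic orbits through representations and finite quotients
follows Jiang~\cite{Ji} and Liu~\cite{Liu}.
Theorem~\ref{Lef_thm} and Corollary~\ref{Enr_crl} are proved in Section~\ref{inf_sec}.
The argument combines the mechanism behind \cite[Theorem~1.1]{TZ}
with Nori's idea~\cite{No} of lifting a moving curve to a cover.
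Moving a constraint onto a torus is a familiar step in the GW-theory of elliptic surfaces;
see~\cite{MP}, for example.\\

\noindent
These results fall short of the problems that motivate them.
We do not classify the symplectic forms on $S^1\times M$,
and Corollary~\ref{Enr_crl} does not exclude every infinite fundamental group.
Theorem~\ref{IP_thm} does not cover IP-counts with nonempty contact vectors.

\section{General topological context}
\label{top_sec}

\subsection{Finite quotients}

\noindent
Let $\pi$ be a group acting on a finite set~$S$.
The number $|S^H|$ of points fixed by a subgroup~$H$
depends only on the profinite conjugacy class~$\cH$ of~$H$; we also write it as~$|S^{\cH}|$.
The first lemma is Burnside's argument on the table of marks.

\begin{lmm}\label{marks_lmm}
Suppose $\cH_1,\ldots,\cH_r$ are distinct profinite conjugacy classes and $c_1,\ldots,c_r\in\Q$.
If $\sum_ic_i|S^{\cH_i}|=0$ for every finite transitive $\pi$-set~$S$, then all $c_i$ vanish.
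\end{lmm}

\begin{proof}
Choose a finite quotient~$G$ in which the images~$G_i$ of representatives of the classes~$\cH_i$
are pairwise non-conjugate.
Among the indices with $c_i\ne0$, take $j$ with $|G_j|$ minimal and set $S=G/G_j$.
The group~$G_i$ fixes a point of~$S$ only if it is conjugate to a subgroup of~$G_j$.
The sum thus reduces to $c_j|S^{G_j}|\ne0$, a contradiction.
\end{proof}

\noindent
A group is \textsf{conjugacy separable} if any two non-conjugate elements
remain non-conjugate in some finite quotient.
The fundamental groups of closed orientable three-manifolds have this property~\cite{HWZ}.

\begin{lmm}\label{cyc_lmm}
Suppose $\pi$ is conjugacy separable, $\xi\colon\pi\lra\Z$ is a homomorphism,
and $\xi(\ga),\xi(\de)>0$.
If $\langle\ga\rangle$ and $\langle\de\rangle$ are profinitely conjugate,
then $\ga$ and $\de$ are conjugate.
\end{lmm}

\begin{proof}
Reducing $\xi$ modulo $\xi(\ga)\xi(\de)$ shows that $\xi(\ga)=\xi(\de)$; call this number~$a$.
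Let $G$ be a finite quotient of~$\pi$.
In the image of~$\pi$ in $G\times\Z_{a|G|}$, the element~$\ga$ is conjugate to a power~$\de^n$.
The second component gives $n\equiv1$ modulo~$|G|$.
Thus, $\ga$ and~$\de$ are conjugate in~$G$.
\end{proof}

\subsection{Rim tori}

\noindent
The next statement is the case of \cite[Lemma~6.3]{TZ} in which
the rim tori cover is the universal cover of the divisor.

\begin{lmm}\label{rim_lmm}
Suppose $b_1(X)=0$ and $T\subset X$ is an embedded torus.
Let $(u_t)_{t\in S^1}$ be a smooth family of maps to~$X$
from the fibers of a bundle of closed oriented surfaces over~$S^1$.
If each $u_t$ meets~$T$ once and transversally,
then the loop of the intersection points is contractible in~$T$.
\end{lmm}

\begin{proof}
The total space of the bundle defines a class $Y\in H_3(X;\Z)$,
and the loop represents $\pm Y\cap T\in H_1(T;\Z)=\pi_1(T)$.
On the other hand, $H_3(X;\Z)\cong H^1(X;\Z)=0$.
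\end{proof}

\section{Curves in four-manifolds}
\label{curve_sec}

\noindent
We use Gromov compactness, generic regularity of simple curves,
positivity of intersections, and the adjunction formula without further comment; see~\cite{MS2}.

\subsection{Admissible almost complex structures}
\label{adm_subs}

\noindent
We call a tame~$J$ \textsf{admissible} if every unbranched cover of
every simple closed $J$-holomorphic curve, including the curve itself, is Fredholm regular.
By \cite[Theorem~B]{We}, such structures are generic among the tame ones and among the compatible ones;
for embedded tori, this goes back to~\cite{T1}.
A simple curve in a finite cover of~$X$ projects to an unbranched cover of a simple curve in~$X$
with the same linearized operator.
Thus, admissibility passes to finite covers.\\

\noindent
A regular simple curve~$C$ of genus~$g$ satisfies $g-1-K\!\cdot\!C\ge0$.
If $g=0$, smoothing its singularities produces a connected symplectic surface with $K\!\cdot\!C<0$.
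Such a surface is an exceptional sphere unless $X$ is rational or ruled~\cite{MS}.
By our standing assumption, $g\ge1$.
In particular, the finite covers of~$X$ carry tame structures without holomorphic spheres,
and so they also satisfy the standing assumption.
If $\de(C)\ge0$ is the number of singularities in the adjunction formula, then
\begin{equation}\label{adj_e}
d(C)=(g-1-K\!\cdot\!C)+\de(C)\ge0,\qquad C^2=d(C)+\de(C)+g-1\ge0.
\end{equation}

\begin{lmm}\label{str_lmm}
Let $J$ be admissible.
\begin{enumerate}
\item Suppose $A=\sum m_i[C_i]$ for distinct simple $J$-holomorphic curves~$C_i$ and $m_i\in\Z^+$.
If $d(A)=0$, then the curves~$C_i$ are embedded and disjoint, $d(C_i)=0$,
and $m_i=1$ unless $C_i$ is a torus with $C_i^2=0$.
\item Let $A\in\cA_\om$. The elements of $\ov\fM(A;J)$ are embeddings if $A^2>0$
and unbranched covers of embedded tori if $A^2=0$.
They are regular, and only finitely many of them, over all~$A$, have area below a given bound.
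\end{enumerate}
\end{lmm}

\begin{proof}
By~\eqref{adj_e}, all terms on the right-hand side of
$$2d(A)=\sum_i2m_i\,d(C_i)+\sum_i(m_i^2-m_i)\,C_i^2+\sum_{i\ne j}m_im_j\,C_i\!\cdot\!C_j$$
are nonnegative. Their vanishing gives the first claim.
Thus, the image of an element of $\ov\fM(A;J)$ is a single embedded curve of genus $A^2+1$.
The domain has the same arithmetic genus, so it is smooth and the map is unbranched.
Regularity holds by admissibility, and finiteness then follows from compactness.
\end{proof}

\subsection{Taubes's invariant}

\noindent
For a class~$A$ with $d(A)=0$, Taubes's invariant $\Gr_\om(A)$ of~\cite{T1}
counts the collections $\{(C_i,m_i)\}$ of Lemma~\ref{str_lmm}(1) for a generic compatible~$J$,
and $\Gr_\om(0)=1$.
The weight of a collection is the product of the weights of its members.
A curve of positive square is weighted by its sign.
A torus~$C$ has a sign $\ep(C,\io)$ for each $\io\in H^1(C;\Z_2)$,
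that of its normal operator twisted by~$\io$.
Let $j$ be the number of nonzero~$\io$ with $\ep(C,\io)=-1$.
Set $e=1$ if $j\ge2$ and $e=0$ otherwise.
The weight of $(C,m)$ is the coefficient of~$t^m$ in
$$P_C(t)=\bigg(\frac{(1-t^2)^j}{(1-t)(1-t^4)^e}\bigg)^{\ep(C,0)}.$$
For $d(A)>0$, $\Gr_\om(A)$ similarly counts disjoint unions of embedded curves
through $d(A)$ generic points.\\

\noindent
By~\cite{T2},
\begin{equation}\label{SWGr_e}
\Gr_\om(A)=\pm\SW(\fs_\om+A),
\end{equation}
with a sign independent of~$A$.
If $b^+(X)=1$, the Seiberg-Witten invariant is taken in the chamber determined by
the component of the positive cone containing~$[\om]$.
In particular,
\begin{equation}\label{pos_e}
\SW(\fs_\om+A)\ne0\quad\Longrightarrow\quad A=0~~\hbox{or}~~\om(A)>0.
\end{equation}

\begin{lmm}[\cite{IPRT}]\label{exp_lmm}
Let $\mu$ be the M\"obius function.
If $d(A)=0$, then $\Gr_\om(A)$ is the coefficient of~$t^A$~in
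\begin{equation}\label{exp_e}
\exp\bigg(\sum_{B\in\cA_\om,\,B^2>0}\GW_\om(B)\,t^B+
\sum_{B\in\cA_\om,\,B^2=0}\GW_\om(B)\sum_{m\ge1}\mu(m)\,t^{mB}\bigg).
\end{equation}
\end{lmm}

\begin{proof}
Let $C$ be an embedded torus and $C_\La$ be its cover corresponding to
a subgroup $\La\subset\pi_1(C)$ of index~$|\La|$.
The normal operator of~$C_\La$ splits according to the characters of the deck group,
and the non-real characters do not affect its sign.
Thus, $\ep(C_\La)$ is the product of the signs $\ep(C,\io)$ with $\io|_\La=0$.
Let $s(t)=\sum_\La t^{|\La|}/|\La|$.
The subgroups of a fixed index~2 subgroup contribute $s(t^2)/2$ to this sum,
and the subgroups of $2\pi_1(C)$ contribute $s(t^4)/4$. It follows that
$$\sum_\La\frac{\ep(C_\La)}{|\La|}\,t^{|\La|}=\ep(C,0)\big(s(t)-j\,s(t^2)+e\,s(t^4)\big).$$
Since $\sum_m\mu(m)s(t^m)=-\log(1-t)$,
the covers of~$C$ contribute the factor $P_C(t^{[C]})$ to~\eqref{exp_e}.
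A curve~$C$ of positive square contributes $\exp(\ep(C)t^{[C]})$.
By Lemma~\ref{str_lmm}(1), the monomials of degree~$A$ in the product of these factors
are those counted by $\Gr_\om(A)$.
\end{proof}

\begin{prp}\label{conn_prp}
If $\om_0$ and $\om_1$ are as in Theorem~\ref{main_thm}, then $\GW_{\om_0}=\GW_{\om_1}$.
This function is supported on the semigroup~$\Sigma$ generated by the classes
$A\in\cA_{\om_0}$ with $\Gr_{\om_0}(A)\ne0$.
\end{prp}

\begin{proof}
By~\eqref{SWGr_e} and $\Gr_{\om_i}(0)=1$, $\Gr_{\om_0}=\Gr_{\om_1}$.
By Lemma~\ref{exp_lmm}, $\Gr_{\om_i}(A)-\GW_{\om_i}(A)$ is a universal linear combination
of products of numbers $\GW_{\om_i}(B_l)$, where $A=\sum m_lB_l$ and $\sum m_l\ge2$.
Induction on the $\om_i$-area shows that $\GW_{\om_i}$ is supported on~$\Sigma$.
By compactness, only finitely many elements of~$\Sigma$ have $\om_0$-area below a given bound.
Induction on the $\om_0$-area in~$\Sigma$ now gives the equality.
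\end{proof}

\section{Finite covers}
\label{fin_sec}

\subsection{Proof of Theorem~\ref{main_thm}}

\noindent
Let $J$ be admissible, $S$ be a finite transitive $\pi_1(X)$-set,
and $p\colon\wt X\lra X$ be the corresponding cover.
A map $u\in\ov\fM(A;J)$ has $|S^{\pi(u)}|$ lifts to~$\wt X$.
Each of them is regular and has the sign of~$u$.
By Lemma~\ref{str_lmm}(2), its degree~$\wt A$ satisfies
\begin{equation}\label{lift_e}
p_*\wt A=A,\qquad \wt A^2=A^2.
\end{equation}
Conversely, a class satisfying~\eqref{lift_e} lies in~$\cA_{p^*\om}$,
and every element of $\ov\fM(\wt A;p^*J)$ is such a lift.
The group $\Aut(u)$ acts on the set of lifts of~$u$.
The orbits are the isomorphism classes of lifts, and the stabilizers are their automorphism groups.
Thus,
\begin{equation}\label{cov_e}
\sum_\cH|S^\cH|\,\GW_\om(A,\cH)=\sum_{\wt A}\GW_{p^*\om}(\wt A),
\end{equation}
where $\wt A$ runs over the solutions of~\eqref{lift_e}.
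Both sums have finitely many nonzero terms.\\

\noindent
The right-hand side of~\eqref{cov_e} does not depend on~$J$.
The forms $p^*\om_0$ and $p^*\om_1$ satisfy the assumptions of the theorem,
because $b^+(\wt X)\ge b^+(X)$.
By Proposition~\ref{conn_prp}, the right-hand side is thus the same for $\om_0$ and~$\om_1$.
The first two claims now follow from Lemma~\ref{marks_lmm}.
If $\om_0$ and~$\om_1$ are cohomologous, they determine the same orientation and chamber.
Write $\fs_{\om_1}=\fs_{\om_0}+A$.
Applying~\eqref{pos_e} to $(\om_0,A)$ and to $(\om_1,-A)$ gives $A=0$.\qed

\subsection{Proof of Theorem~\ref{IP_thm}}

\noindent
Fix a framing of the normal bundle of~$V$.
Let $X^\circ$ be the complement of a tubular neighborhood of~$V$.
Form $W$ by gluing two copies of~$X^\circ$ by the map~$\tau$ of $V\times S^1$
that reflects the circle.
Denote the inclusions of the two copies by $\io$ and~$\io'$,
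and the inclusion of $V\times S^1$ into~$X^\circ$ by~$j$.
The symplectic sum construction applied to~$\om_i$ gives a symplectic form~$\Om_i$ on~$W$.
It is minimal by~\cite{Us}, and $b^+(W)\ge2(b^+(X)-1)>1$.\\

\noindent
Write $\fs_{\Om_1}=\fs_{\Om_0}+B$.
The class $[\Om_0]-[\Om_1]$ vanishes on both copies of~$X^\circ$.
Its Poincar\'e dual is thus a real combination of $[V]$ and rim tori.
The canonical classes of $\Om_0$ and~$\Om_1$ agree on~$[V]$ by adjunction.
They vanish on the rim tori, which have Lagrangian representatives.
Thus, $\Om_0(B)=\Om_1(B)$, and~\eqref{pos_e} gives $B=0$.
By Proposition~\ref{conn_prp}, it remains to show that
\begin{equation}\label{IPW_e}
\IP_{\om_i}(A)=\GW_{\Om_i}(\io_*A).
\end{equation}

\noindent
Choose almost complex structures on~$X$ and~$W$ that agree on~$X^\circ$
and are products near~$V$ and on the neck.
A connected curve with zero intersection number with~$V$
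either lies in a parallel copy of~$V$ or misses all of these copies.
No multiple of~$[V]$ lies in~$\cA_{\om_i}$ or~$\cA_{\Om_i}$, since $V^2=0<K\!\cdot\!V$.
Thus, $\IP_{\om_i}(A)$ counts the stable maps to~$X^\circ$ of degree~$A$,
and each stable map to~$W$ of degree~$\io_*A$ lies in one copy of~$X^\circ$.\\

\noindent
By Mayer-Vietoris, the kernel of $\io_*+\io_*'$ consists of the pairs
$(j_*z,-j_*\tau_*z)$ with $z\in H_2(V\times S^1;\Z)$.
Write $z=n[V]+r$ with $r$ a rim class, so that $\tau_*z=n[V]-r$.
If $j_*\tau_*z=0$, then mapping to $H_2(X;\Z)$ gives $n=0$, and so $j_*z=0$.
Thus, $\io_*$ is injective.
If $\io_*A$ were in the image of~$\io_*'$, then $A=j_*z$ would map to a multiple of~$[V]$.
The two sides of~\eqref{IPW_e} are therefore the virtual counts of the same moduli space.\qed

\subsection{Proof of Theorem~\ref{orbit_thm}}

\noindent
The manifold $X=S^1\times M$ is aspherical and so satisfies the standing assumption.
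Since taming is an open condition, we can assume that $\xi$ is rational.
A nontrivial abelian subgroup of~$\pi_1(M)$ is infinite cyclic.
Thus, a map~$u$ of positive area from a torus to~$X$
is homotopic to a finite cover of $S^1\times\de$, where $\xi(\de)>0$
and $\de$ generates the projection $\ov\pi(u)$ of~$\pi(u)$ to~$\pi_1(M)$.
If $\ga$ is not a proper power, the subgroup $\Z\times\langle\ga\rangle$
is maximal abelian and is its own normalizer.
In particular, every $J$-holomorphic torus homotopic to $S^1\times\ga$ is simple.\\

\noindent
{\bf Step 1: reduction of (2) to the case $b_1(M)\ge2$.}
The element~$\ga$ lies in a quasi-convex free subgroup $F\subset\pi_1(M)$ of rank~2;
see~\cite{Ar}.
By \cite{Ag,HW}, some finite-index subgroup $\Ga\subset\pi_1(M)$ retracts onto $F\cap\Ga$.
Replacing $\Ga$ by the intersection of its $F$-conjugates,
and restricting the retraction, we can assume that $F$ normalizes~$\Ga$;
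here we first take $\Ga$ inside a normal special subgroup~$\Ga_0$ with $F\cap\Ga=F\cap\Ga_0$.
The injection $H_1(F\cap\Ga;\Q)\lra H_1(\Ga;\Q)$ is equivariant
for the finite group $F/(F\cap\Ga)$.
Taking coinvariants shows that $H_1(F;\Q)$ injects into $H_1(\Ga F;\Q)$.
The cover $M'\lra M$ corresponding to $\Ga F$ thus has $b_1(M')\ge2$.\\

\noindent
Since $\Z\times\langle\ga\rangle$ is its own normalizer,
a torus in~$X$ homotopic to $S^1\times\ga$ has exactly one lift to $S^1\times M'$
homotopic to $S^1\times\ga$.
The loop~$\ga$ is homotopic to an orbit in~$M'$ if and only if this is so in~$M$,
and the indices agree.
We can therefore assume that $b_1(M)\ge2$.
After rescaling~$\om$, we can also assume that $\xi$ is a primitive integral class.
Let $\vph$ be its pseudo-Anosov monodromy.\\

\noindent
{\bf Step 2: the counts in finite covers.}
Let $S$ be a finite transitive $\pi_1(M)$-set, $\wt M$ be the corresponding cover,
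and $\wt\vph$ be the return map on the full preimage of the fiber.
Every basic class of $S^1\times\wt M$ is pulled back from~$\wt M$.
The Seiberg-Witten polynomial is the multivariable Alexander polynomial of~$\wt M$ up to a unit;
see \cite{MT,Bal}.
Its specialization along a fibered class is the Lefschetz zeta function
of the monodromy up to a unit; see \cite[Section~5]{Mc}.
By~\eqref{SWGr_e}, $\Gr$ is thus supported on the classes $[S^1]\times c$, and
\begin{equation}\label{zeta_e}
\sum_c\Gr\big([S^1]\times c\big)\,t^{\xi(c)}
=\exp\sum_{n\ge1}\frac{L(\wt\vph^{\,n})}{n}\,t^n,
\end{equation}
where $L$ is the Lefschetz number.
No unit appears in~\eqref{zeta_e}, because both sides are power series with constant term~1.\\

\noindent
The classes $[S^1]\times c$ pair to zero with each other and with the canonical class.
By Proposition~\ref{conn_prp}, $\GW$ is also supported on these classes.
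Let $N_m(S)$ be the sum of the GW-invariants of $S^1\times\wt M$ in the degrees of area~$m$.
Lemma~\ref{exp_lmm}, \eqref{zeta_e}, and M\"obius inversion give
$$N_m(S)=\sum_{n|m}\frac{L(\wt\vph^{\,n})}{n}\,.$$
A point $x\in\Fix(\vph^n)$ determines a conjugacy class $\ga_x$ in~$\pi_1(M)$ with $\xi(\ga_x)=n$.
There are $|S^{\langle\ga_x\rangle}|$ fixed points of~$\wt\vph^{\,n}$ over~$x$,
each of the same index as~$x$.
The Lefschetz-Hopf formula and~\eqref{cov_e} now give
\begin{equation}\label{orb_e}
\sum_u\frac{\ep(u)}{|\Aut(u)|}\,\big|S^{\ov\pi(u)}\big|
=\sum_{n|m}\frac1n\sum_{x\in\Fix(\vph^n)}\ind(\vph^n,x)\,\big|S^{\langle\ga_x\rangle}\big|,
\end{equation}
where $u$ runs over the $J$-holomorphic genus~1 maps to~$X$ of area~$m$.\\

\noindent
{\bf Step 3: proof of (2).}
Take $m=\xi(\ga)$.
By Lemmas~\ref{marks_lmm} and~\ref{cyc_lmm}, we can equate the terms in~\eqref{orb_e}
whose subgroup is conjugate to~$\langle\ga\rangle$.
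On the left-hand side, these come from the maps homotopic to $S^1\times\ga$.
They are simple and so have no automorphisms.
On the right-hand side, these are the terms with $n=m$ and $\ga_x$ conjugate to~$\ga$.\\

\noindent
Each lift of a power of~$\vph$ to the universal cover of the fiber
has at most one fixed point; see \cite{FLP,JG}.
It follows that the simple closed orbits of~$\Phi$ are not proper powers and are pairwise non-conjugate.
The relevant points~$x$ thus form either the empty set or a single orbit of $m$ points.
This establishes~(2).\\

\noindent
{\bf Step 4: proof of (1).}
Approximate $J$ by admissible structures.
By~(2), each of them has a torus homotopic to $S^1\times\ga$.
These tori are $\pi_1$-injective and $\pi_2(X)=0$,
so a subsequence converges to a $J$-holomorphic torus in the same homotopy class.
The limit is simple, and its degree satisfies $A^2=K\!\cdot\!A=0$.
It is thus embedded by adjunction.
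The tori of two distinct orbits are distinct and have intersection number zero, so they are disjoint.\qed

\section{Infinite covers}
\label{inf_sec}

\noindent
Let $X$, $T$, and $k$ be as in Theorem~\ref{Lef_thm} and $F=[T]$.
Since $F$ is primitive, there is a class~$A$ with $A\!\cdot\!F=1$.
For $n\in\Z$,
\begin{equation}\label{dA_e}
d(A+nF)=d(A)+n.
\end{equation}
We can thus assume that $d(A)=0$, and so $A^2=K\!\cdot\!A=k$.
We will count the genus $k+2$ curves of degree $A+nF$ through a point of~$T$.

\subsection{Curves near the torus}

\noindent
Identify a closed neighborhood~$U$ of~$T$ symplectically with $E\times D$,
where $E=\C/\Ga$ is a flat torus and $D$ is a disk.
Let $E_z=E\times\{z\}$, so that $T=E_0$.
Choose a tame~$J$ which is the product structure on~$U$ and is generic on its complement.
Every simple $J$-holomorphic curve is then either regular or one of the tori~$E_z$.
In particular, there are no spheres, and~\eqref{adj_e} holds for all simple curves.\\

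\noindent
We call a simple curve~$C$ \textsf{vertical} if $C\!\cdot\!F=0$
and \textsf{horizontal} if $C\!\cdot\!F=1$.
A vertical curve is a torus.
Indeed, $C^2\ge0$ and $b^+(X)=1$ make its class a multiple of~$F$ modulo torsion,
and~\eqref{adj_e} then gives $g=1$.
A horizontal curve has $K\!\cdot\!C=k$, and so its genus is at least $k+1$.
The horizontal curves of genus exactly $k+1$ are isolated and cannot degenerate.
Thus, only finitely many of them have area below a given bound.
The simple curves of degree~$A$ are embedded and have genus $k+1$ by~\eqref{adj_e}.
We denote them by $C_1,\ldots,C_r$.
Each of them meets~$U$ in the graph of a holomorphic map $D\lra E$.\\

\noindent
Let $p\colon\wt X\lra X$ be a connected, possibly infinite, cover.
Suppose $p^{-1}(T)$ has a compact component~$\wt E$, of degree~$n$ over~$T$.
It has a neighborhood $\wt E\times D$, with $\wt E=\wt E_0$.
Let $\ov\fM$ be the space of stable $p^*J$-holomorphic maps of genus $k+2$ to~$\wt X$
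that have intersection number~1 with~$\wt E$ and project to maps of degree $A+nF$.
This space is compact, because all of its elements meet the compact set~$\wt E$.
Let $\fM\subset\ov\fM$ be the subspace of maps with smooth domain.
They project to horizontal curves and so are regular.
Thus, $\fM$ is an oriented surface.
The unique intersection point with~$\wt E$ defines a smooth map
$$c\colon\fM\lra\wt E.$$

\noindent
The horizontal component of an element of $\ov\fM-\fM$ has genus $k+1$.
There is at most one other nonconstant component, and it has genus~1.
Suppose the latter covers some~$\wt E_z$, with degree~$j$.
The horizontal component then projects to a curve of degree $A+n(1-j)F$.
By \eqref{adj_e} and~\eqref{dA_e}, $j=1$.
The element is thus a nodal curve
\begin{equation}\label{nodal_e}
\wt C\cup\wt E_z,
\end{equation}
where $\wt C$ meets~$\wt E$ and is mapped isomorphically onto some~$C_i$.
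We call such a curve~$\wt C$ a \textsf{closed lift} of~$C_i$.\\

\noindent
No element of~$\fM$ is close to a curve~\eqref{nodal_e} with $z$ in the interior of~$D$.
The part of such an element over a small disk around~$z$ would have genus~1,
but it is mapped to this disk properly and holomorphically with degree~1.
Let $Z\subset\wt E$ be the finite set of points at which
the horizontal components of the elements of $\ov\fM-\fM$ meet~$\wt E$.
It follows that $c$ is proper over $\wt E-Z$.

\begin{lmm}\label{deg_lmm}
The degree of $c$ over $\wt E-Z$ is zero.
\end{lmm}

\begin{proof}
By Lemma~\ref{rim_lmm}, $p\circ c\colon\fM\lra T$ is trivial on fundamental groups.
Thus, $c$ lifts to a map~$\hat c$ to the universal cover~$\C$ of~$\wt E$.
This lift is proper over the complement of the preimage of~$Z$, which is connected.
It therefore has a constant degree there.
A regular value of~$c$ outside of~$Z$ has infinitely many preimages in~$\C$,
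and only finitely many of them are in the image of~$\hat c$.
The degree of~$\hat c$ is thus zero, and so is the degree of~$c$.
\end{proof}

\subsection{Local contributions}

\noindent
Let $x\in\wt E-Z$.
A curve $\wt C\cup\wt E$ is an isolated point in the space of elements of~$\ov\fM$ through~$x$.
All stable maps near it are simple.
For a generic small perturbation of the almost complex structure,
the nearby curves through~$x$ are thus smooth, regular, and finite in number.
Their signed count is the \textsf{local contribution} of~$\wt C\cup\wt E$.
Singular curves through~$x$ occur only in codimension~2.
By the usual cobordism argument, the local contribution does not depend on the perturbation.
For the same reason, it is constant in any family of targets, structures, and points
in which the nodal curve stays uniformly isolated.

\begin{lmm}\label{loc_lmm}
The local contribution of $\wt C\cup\wt E$ depends only on the curve $C_i=p(\wt C)$.
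\end{lmm}

\begin{proof}
After a fiberwise translation of $E\times D$, we can assume that $C_i\cap U=\{0\}\times D$.
Choose a neighborhood~$O$ of~$C_i$ with $O\cap U=\Delta\times D$,
where $\Delta\subset E$ is a small disk around~0.
Let $\Ga'\subset\C$ be a lattice such that $\Delta$ embeds into~$\C/\Ga'$.
Gluing $O$ to $(\C/\Ga')\times D$ along $\Delta\times D$ produces
an almost complex manifold~$N(\Ga')$ containing the nodal curve $C_i\cup(\C/\Ga')$.
For $\Ga'=\pi_1(\wt E)\subset\Ga$ and $O$ sufficiently thin,
it is isomorphic to a neighborhood of $\wt C\cup\wt E$ in~$\wt X$.\\

\noindent
Shrinking~$\Delta$ if necessary, we can join this lattice to~$\Ga$ by a path of such lattices.
We can also join the two constraint points by a path that avoids the node.
Along this path, the stable maps near the nodal curve are the unions of~$C_i$ with nearby fibers:
$C_i$ is isolated, and smoothings are excluded by the degree argument above.
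Only one of these unions passes through the constraint.
The local contribution is therefore the same as for $\wt X=X$.
\end{proof}

\noindent
We denote the common value in Lemma~\ref{loc_lmm} by~$m_i$.

\begin{prp}\label{count_prp}
The sum $m_1+\ldots+m_r$ is $\pm1$.
If $\wt X\lra X$ is an infinite cover,
then the sum of the numbers~$m_i$ over all closed lifts of the curves~$C_i$ that meet~$\wt E$ is zero.
\end{prp}

\begin{proof}
Let $x\in\wt E-Z$ be a regular value of~$c$.
The elements of~$\ov\fM$ through~$x$ are those of $c^{-1}(x)$ and the curves $\wt C\cup\wt E$.
Let $J'$ be a generic structure on~$X$ close to~$J$,
and let $N$ be the signed number of $p^*J'$-holomorphic curves
of the same genus and degrees through~$x$.
By Lemmas~\ref{deg_lmm} and~\ref{loc_lmm},
$N$ is the sum of the numbers~$m_i$ over the closed lifts that meet~$\wt E$.\\

\noindent
Suppose first that $\wt X=X$, and let $B=A+F$.
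Since $B^2>0$ and $b^+(X)=1$, the curves counted by $\Gr_\om(B)$ are connected.
They have genus $k+2$, and $d(B)=1$. Thus, $N=\Gr_\om(B)$.
All $J$-holomorphic curves pair nonnegatively with~$F$, while $(K-B)\!\cdot\!F=-1$.
Thus, $\Gr_\om(K-B)=0$.
Since $b_1(X)=0$ and $d(B)\ge0$, the wall-crossing formula~\cite{LL} gives $\Gr_\om(B)=\pm1$.\\

\noindent
Suppose now that $\wt X$ is not compact.
The singular $p^*J'$-holomorphic stable maps in question
lie over finitely many curves in~$X$, namely horizontal curves of genus $k+1$ and vertical tori.
The complement in~$\wt X$ of the preimage of these curves is connected.
Over this complement, the evaluation map from the universal curve is proper, and its degree is~$N$.
All the curves meet~$\wt E$ and have bounded area, so they lie in a compact subset of~$\wt X$.
The evaluation map thus misses an open set, and $N=0$.
\end{proof}

\subsection{Proofs of Theorem~\ref{Lef_thm} and Corollary~\ref{Enr_crl}}

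\begin{proof}[{\bf Proof of Theorem~\ref{Lef_thm}}]
Fix a base point in~$T$ and a finite-index subgroup $\La\subset\pi_1(T)$.
Let $E_\La\lra T$ be the corresponding based cover.
Let $I$ be the set of pairs $(i,q)$, where $q\in E_\La$ lies over the point $C_i\cap T$.
A path in~$E_\La$ from the base point to~$q$ determines a homomorphism $\pi_1(C_i)\lra\pi_1(X)$.
Let $G_{i,q}\subset\pi_1(X)$ be the subgroup generated by its image and the image of~$\La$.
It does not depend on the path.\\

\noindent
Suppose $G\subset\pi_1(X)$ has infinite index and contains the image of~$\La$.
Let $\wt X$ be the corresponding based cover
and $\wt E$ be the component of the preimage of~$T$ through the base point.
The torus~$E_\La$ covers~$\wt E$.
The lift of~$C_i$ through the image of~$q$ in~$\wt E$ is closed if and only if $G_{i,q}\subset G$.
A closed lift meets~$\wt E$ once,
so it arises from as many pairs $(i,q)$ as the degree of $E_\La\lra\wt E$.
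By Proposition~\ref{count_prp},
\begin{equation}\label{sub_e}
\sum_{(i,q)\in I,~G_{i,q}\subset G}m_i=0.
\end{equation}

\noindent
Assume that every subgroup~$G_{i,q}$ has infinite index.
Apply~\eqref{sub_e} to these subgroups, by induction with respect to inclusion.
We find that the sum of the numbers~$m_i$ over the pairs with $G_{i,q}=G$ vanishes for every~$G$.
Adding up these equalities gives
$$0=\sum_{(i,q)\in I}m_i=[\pi_1(T)\!:\!\La]\,(m_1+\ldots+m_r),$$
which contradicts Proposition~\ref{count_prp}.
Thus, some~$G_{i,q}$ has finite index.
Changing~$q$ conjugates this subgroup by an element of~$\pi_1(T)$,
so the property depends only on $i$ and~$\La$.
One index~$i$ has this property for infinitely many of the subgroups $\La=n!\,\pi_1(T)$.
It then has it for all~$\La$, and we take $C=C_i$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary~\ref{Enr_crl}}]
The relation $K^2=2\chi+3\sigma$ gives $b^-(X)=9$ and $\chi(X)=12$.
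Thus, there is a class~$F$, primitive modulo torsion, with $F^2=0$ and $\om(F)>0$.
By wall-crossing and~\eqref{pos_e}, $\Gr_\om(F)=\pm1$.
The curves in a collection of degree~$F$ are disjoint and have nonnegative squares.
Since $b^+(X)=1$, their classes are positive multiples of~$F$ modulo torsion.
The collection therefore consists of a single embedded torus~$T$.\\

\noindent
Theorem~\ref{Lef_thm} with $k=0$ provides the second torus~$C$.
By \cite{Li,Bau}, a symplectic four-manifold with torsion canonical class has $\chi\le24$.
Thus, every finite-index subgroup of $\pi=\pi_1(X)$ has index at most~2.
This establishes the first claim.
The theorem also shows that
\begin{equation}\label{va_e}
\pi/\langle\!\langle\La\rangle\!\rangle~\hbox{is virtually abelian
for every finite-index subgroup}~\La\subset\pi_1(T),
\end{equation}
where $\langle\!\langle\La\rangle\!\rangle$ is the normal closure of the image of~$\La$.\\

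\noindent
If $\pi$ is a torsion group, then some~$\La$ has trivial image,
and $\pi$ is virtually abelian by~\eqref{va_e}.
Suppose $\pi$ is a non-elementary hyperbolic group.
The image of~$\pi_1(T)$ is then virtually cyclic, and it is infinite by~\eqref{va_e}.
Let $a$ be an element of infinite order in this image.
By \cite{Ol,De}, $\pi/\langle\!\langle a^N\rangle\!\rangle$
is a non-elementary hyperbolic group for some $N\in\Z^+$.
This contradicts~\eqref{va_e} for the preimage~$\La$ of~$\langle a^N\rangle$.\\

\noindent
In both cases, $\pi$ is thus virtually abelian and so residually finite.
It follows that $|\pi|\le2$.
The intersection form of~$X$ is even of signature~$-8$, so $\pi=\Z_2$ by Rokhlin's theorem.
The manifold~$X$ is not spin, while its universal cover is.
By~\cite{HK}, $X$ is homeomorphic to the Enriques surface.
\end{proof}

\end{document}
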